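\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\bibpunct{(}{)}{;}{a}{}{,}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\def\E{\mathbb E}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\En{\mathcal E}
\def\Vs{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\loss}{loss}

\begin{document}

\title{\bf A Faster Subexponential Algorithm for Unique Games through Optimal Threshold-Rank Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article determines how far the threshold rank of a graph can be reduced by decomposing it into overlapping pieces, and uses the answer to speed up the subexponential algorithm for Unique Games. Existing decompositions cut the graph repeatedly and pay for each cut through Cheeger's inequality. The proposed approach splits vertices fractionally, charges each split to the information it reveals, and rounds only once. It shows that, at the price of a fraction $s$ of the edge weight, any $n$-vertex graph decomposes into pieces with $O(n^{O(\log\kappa/\kappa)})$ Laplacian eigenvalues below $s/\kappa$. The same exponent governs the opposite regime of large overlap. In particular, the edges of any graph can be partitioned into subgraphs of polylogarithmic threshold rank with each vertex in at most $n^{\epsilon}$ of them. Hypercube examples show that the exponent has the optimal order in both regimes. Finally, for a unique game with alphabet size $q$ and value $1-\epsilon$, the article gives an algorithm that finds a labeling of value $1-O(\sqrt{\epsilon\log(1/\beta)/\beta})$ in time $\exp(O(qn^{\beta}))$. For reaching value $1/2$, this lowers the exponent of $n$ from $O(\epsilon^{1/3})$ to $O(\epsilon\log(1/\epsilon))$.
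\end{abstract}

\section{Introduction}

Breaking a graph into well-connected parts while sacrificing few edges is a basic step in algorithm design. For constraint satisfaction, a useful measure of connectivity is the threshold rank, the number of large eigenvalues of the random walk. Many problems on a graph of small threshold rank can be solved by searching the top eigenspace \citep{kolla} or by semidefinite hierarchies \citep{brs,gs}, in time exponential in that rank. However, a general graph may have a very large threshold rank. The running time then depends on how much the rank can be reduced for a given loss of edges. This article determines that trade-off, up to a constant factor in the exponent, when the parts may overlap.

The main application is the Unique Games problem of \citet{khot}. Consider a game with $n$ variables and $q$ labels in which a fraction $1-\epsilon$ of the constraints can be satisfied. Polynomial-time algorithms reach value $1-O(\sqrt{\epsilon\log q})$ \citep{cmm1} or $1-O(\epsilon\sqrt{\log n\log q})$ \citep{cmm2}, and both bounds become vacuous for fixed $\epsilon$ and large $q$. \citet{abs} obtained the first subexponential algorithm in this range. They showed that a graph with $n^{\beta}$ Laplacian eigenvalues below $\tau$ contains a set of $n^{1-\Omega(\beta)}$ vertices with expansion $O(\sqrt{\tau/\beta})$. Such cuts may have to be nested about $1/\beta$ times, which loses a fraction $O(\sqrt{\tau/\beta^{3}})$ of the edges. Accordingly, the sharpest analysis known to us \citep{thesis} gives value $1-O(\sqrt{\epsilon/\beta^{3}})$ in time $\exp(qn^{O(\beta)})$, and reaching value $1/2$ requires $\beta$ of order $\epsilon^{1/3}$. Related work extends the decomposition to small eigenvalues \citep{dto1} and bounds the threshold rank of special graphs by a power of $\log n$ \citep{ag}. On the negative side, \citet{short} constructed small-set expanders with many large eigenvalues. None of these results identifies the optimal trade-off for decompositions.

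The proposed approach has two steps. First, we run a random walk from each vertex and ask that the logarithm of its collision probability decay geometrically. If it does, the threshold rank is small. If it does not, the walk exhibits a function with small support whose energy is proportional to the logarithm of the inverse measure of that support. Second, we use this function to split the vertices fractionally. The energy lost in a split is then proportional to the information that the split reveals about a random vertex. This information totals at most $\log n$, however many splits occur. Cheeger's inequality enters only afterwards, when a labeling is extracted from a piece.

The contributions are as follows.
\begin{enumerate}
\item[(1)] We decompose any weighted graph, with loss $s$, into fractional pieces having $O(n^{O(\log\kappa/\kappa)})$ Laplacian eigenvalues below $s/\kappa$. A random piece can be sampled in polynomial time.
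\item[(2)] We decompose any simple graph, up to a small fraction of its edges, into subgraphs with overlap $\Lambda$ and $n^{O(\log\kappa/\kappa)}$ eigenvalues of modulus at least $\Lambda^{-1/\kappa}$. For $\Lambda=n^{\epsilon}$ and a fixed threshold, the rank is polylogarithmic.
\item[(3)] We prove that the exponent $\log\kappa/\kappa$ has the optimal order in both statements.
\item[(4)] We improve the guarantee for Unique Games from $1-O(\sqrt{\epsilon/\beta^{3}})$ to $1-O(\sqrt{\epsilon\log(1/\beta)/\beta})$ in time $\exp(O(qn^{\beta}))$.
\end{enumerate}

Several tools are borrowed. The passage from traces to random walks is due to \citet{abs}, and the truncation of a walk is standard in Nash-type arguments \citep{dsc,gmt}. The energy identity for a split is the IMS localization formula \citep{simon}. Lemma~\ref{lem:cheeger} is a version of the local Cheeger inequality of \citet{dto1}, and Algorithm~\ref{alg:overlap} trades degree for size as in the $\alpha$-maximal graphs of \citet{tomon}. The eigenspace search follows \citet{kolla}.

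Section 2 defines the two kinds of decomposition, and Section 3 describes the algorithms that construct them. Section 4 states the upper and lower bounds. Section 5 treats Unique Games, and Section 6 discusses what remains open. The Appendix contains an example and all proofs.

\section{Decompositions and Threshold Rank}

Logarithms are natural. Running times count arithmetic operations, with eigendecompositions and elementary functions treated as exact.

\subsection{Soft Partitions}

A weighted graph on a set $\Vs$ of at most $n$ vertices is a symmetric distribution of a pair $(U,V)\in\Vs^2$. Loops are allowed, and the marginal distribution $\nu$ is positive. For $\phi:\Vs\to\R$, let
\[
\|\phi\|^2=\E\,\phi(U)^2,\qquad \En(\phi)=\tfrac12\E\{\phi(U)-\phi(V)\}^2=\|\phi\|^2-\E\,\phi(U)\phi(V).
\]
A \emph{soft partition} is a finite family $\Phi$ of nonzero functions $\phi:\Vs\to[0,1]$ with $\sum_{\phi\in\Phi}\phi^2=1$. The piece $\phi$ receives the share $\phi(u)\phi(v)$ of the edge $uv$. By the Cauchy--Schwarz inequality, the shares of an edge sum to at most one. The total weight not received by any piece is
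\[
\loss(\Phi)=1-\sum_{\phi\in\Phi}\E\,\phi(U)\phi(V)=\sum_{\phi\in\Phi}\En(\phi).
\]

Each piece carries, on its support, a probability measure and a Dirichlet form:
\[
\pi_\phi(u)=\frac{\nu(u)\phi(u)^2}{\|\phi\|^2},\qquad
\En_\phi(g)=\frac{\E\big[\phi(U)\phi(V)\{g(U)-g(V)\}^2\big]}{2\|\phi\|^2}.
\]
Let $L_\phi$ be the self-adjoint operator on $L^2(\pi_\phi)$ with this quadratic form. The \emph{threshold rank} $N_\tau(\phi)$ is the number of eigenvalues of $L_\phi$ that are at most $\tau$. We write $\|\cdot\|_\pi$ for the norm of $L^2(\pi)$, also for vector-valued functions.

An ordinary partition is the case in which every $\phi$ is an indicator. Then $\loss(\Phi)$ is the weight of the cut edges, and $L_\phi$ is the normalized Laplacian of the induced subgraph with cut edges replaced by loops. Appendix~\ref{app:example} compares the two notions on a cycle.

\subsection{Overlapping Subgraphs}

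Soft partitions are designed for small losses and for eigenvalues of the walk near one. For smaller eigenvalues, we let a vertex belong to many pieces. Let $G$ be a simple graph with degrees $d_G$, and write $d_G(S)=\sum_{v\in S}d_G(v)$. For a subgraph $H$, let $\vol(H)$ be twice its number of edges. If $H$ has no isolated vertices, its random walk $P_H$ has stationary distribution $\pi_H=d_H/\vol(H)$. Let $\rank_\eta(H)$ be the number of eigenvalues of $P_H$ with absolute value at least $\eta$. A family of edge-disjoint subgraphs has \emph{overlap} at most $\Lambda$ if every vertex lies in at most $\Lambda$ of them.

\section{Method}

\subsection{Testing for Geometric Decay}

Fix a target loss $s\in[4/n,1]$ and put $\ell=32\log n/s$. For a piece $\phi$, abbreviate $\pi=\pi_\phi$ and let $P_\phi=(I+L_\phi)^{-1}$. Since $-L_\phi$ generates a reversible Markov chain, $P_\phi$ is a reversible Markov kernel. For a vertex $z$ in the support, define
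\begin{equation}\label{eq:walk}
f_t=P_\phi^{\,t}\,\frac{1_z}{\pi(z)},\qquad a_t=\|f_t\|_\pi^2,\qquad t=0,1,\ldots.
\end{equation}
Each $f_t$ is a probability density with respect to $\pi$, and $a_t$ is nonincreasing. We call $f_t$, $t\ge1$, \emph{slow} if
\begin{equation}\label{eq:slow}
a_t\ge16\qquad\text{and}\qquad \En_\phi(f_t)\le\frac{a_t\log a_t}{\ell}.
\end{equation}
The factor $\log a_t$ allows a more concentrated density to have more energy.

\begin{proposition}[Geometric decay]\label{prop:decay}
Suppose that $\pi(z)\ge n^{-4}$ throughout the support of $\phi$ and that no $f_t$ is slow, for any starting vertex. Then
\[
\tr P_\phi^{2t}\le16\,n^{4\exp(-t/(2\ell))}\qquad\text{for every }t\ge0.
\]
\end{proposition}

Proposition~\ref{prop:decay} says that a piece without slow densities needs no further splitting. Its proof also shows that each walk becomes slow or reaches $a_t<16$ within $O(\ell\log\log n)$ steps.

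\subsection{Constructing Soft Partitions via Splitting}

A function $\theta$ with values in $[0,1]$ splits $\phi$ into
\begin{equation}\label{eq:split}
\phi_0=\phi\,\frac{1-\theta^2}{1+\theta^2},\qquad \phi_1=\phi\,\frac{2\theta}{1+\theta^2},
\end{equation}
which satisfy $\phi_0^2+\phi_1^2=\phi^2$. Algorithm~\ref{alg:soft} obtains $\theta$ by truncating a slow density. It follows only one of the two children.

\begin{algo}[Sampling a piece of a soft partition]\label{alg:soft}\leavevmode
\begin{enumerate}
\item \textbf{(Initialization)} Set $\phi=1$. All ties below are broken by a fixed rule.
\item \textbf{(Light vertices)} If some $z$ in the support has $\pi_\phi(z)<n^{-4}$, set $\theta=1_z$ and go to Step 4.
\item \textbf{(Decay test)} For each $z$ in the support, compute \eqref{eq:walk} until $f_t$ is slow or $a_t<16$. If no slow density occurs, return $\phi$. Otherwise, take a slow $f_t$ and set $g=(f_t-a_t/4)_+$ and $\theta=g/\max g$.
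\item \textbf{(Splitting)} Form \eqref{eq:split}, replace $\phi$ by $\phi_j$ with probability $\|\phi_j\|^2/\|\phi\|^2$, $j=0,1$, and return to Step 2.
\end{enumerate}
\end{algo}

Remark: The function $\theta$ takes both values $0$ and $1$ on the support of $\phi$, so both children are nonzero and have strictly smaller supports. The possible runs therefore form a binary tree of depth less than $n$. Its leaves are a soft partition $\Phi$, and the algorithm returns $\phi\in\Phi$ with probability $\|\phi\|^2$. The tree may be exponentially large, but one run takes polynomial time.

\subsection{Constructing Overlapping Subgraphs via Peeling}

When each cut may lose a constant fraction of the edges, ordinary vertex sets suffice. To \emph{prune at level $r$} a subgraph of $G$, repeatedly delete a vertex $v$ whose current degree is less than $r\,d_G(v)$. In Algorithm~\ref{alg:overlap}, $f_t$ and $a_t$ are defined by \eqref{eq:walk} with $P_H$ and $\pi_H$ in place of $P_\phi$ and $\pi$.

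\begin{algo}[Peeling subgraphs with overlap $\Lambda$]\label{alg:overlap}\leavevmode
\begin{enumerate}
\item \textbf{(Initialization)} Set $F=G$ and $\ell=\lceil24\log n/\log\Lambda\rceil$.
\item \textbf{(Termination)} If $\vol(F)<2\Lambda^{-1/2}\vol(G)$, stop. Otherwise, set $r=\Lambda^{-1/2}$ and let $H$ be $F$ pruned at level $r$.
\item \textbf{(Shrinking)} While some $z$ and $t$ satisfy $a_t\ge64^{\ell}$ and $a_{t+1}\ge\rho a_t$ with $\rho=a_t^{-1/\ell}$, do the following. Take the level set $S$ of $f_t+f_{t+1}$ given by Lemma~\ref{lem:cheeger}, replace $r$ by $\rho^3r$, and replace $H$ by the induced subgraph $H[S]$ pruned at level $r$.
\item \textbf{(Peeling)} Output $H$, delete its edges from $F$, and return to Step 2.
\end{enumerate}
\end{algo}

\section{Theory}

This section bounds the threshold ranks produced by the two algorithms and then shows that the bounds cannot be improved beyond constants in the exponent. In both regimes, $\kappa$ is the ratio of the permitted loss to the spectral threshold, each measured on its natural scale. Put
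\[
R(\kappa)=32\,n^{132\log\kappa/\kappa}.
\]

\begin{theorem}[Soft partitions via Algorithm~\ref{alg:soft}]\label{thm:soft}
For any weighted graph on at most $n$ vertices and any $s\in[4/n,1]$, the soft partition $\Phi$ sampled by Algorithm~\ref{alg:soft} has $\loss(\Phi)\le s$. For every $\phi\in\Phi$ and $\kappa\ge3$, with $\tau=s/\kappa$,
\[
N_\tau(\phi)\le\min_{t\ge0}\,(1+\tau)^{2t}\tr P_\phi^{2t}\le R(\kappa).
\]
\end{theorem}

By Theorem~\ref{thm:soft}, rank $O(n^{\beta})$ at threshold $\tau$ costs a loss of only $O(\tau\log(1/\beta)/\beta)$. One partition serves all values of $\kappa$.

\begin{theorem}[Overlapping subgraphs via Algorithm~\ref{alg:overlap}]\label{thm:overlap}
Let $G$ be a simple graph on $n$ vertices with at least one edge, and let $16\le\Lambda\le n$. In polynomial time, Algorithm~\ref{alg:overlap} outputs edge-disjoint subgraphs that cover all but a fraction $2\Lambda^{-1/2}$ of the edges. Each output $H$ satisfies $d_H(v)\ge d_G(v)/\Lambda$ at all its vertices, so the overlap is at most $\Lambda$. If $\eta\le1/4$ and $\kappa=\log\Lambda/\log(1/\eta)\ge3$, then
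\[
\rank_\eta(H)\le n^{128\log\kappa/\kappa}.
\]
\end{theorem}

Repeating Algorithm~\ref{alg:overlap} on the uncovered edges covers all edges within $2\log_2n$ rounds. Take $\Lambda=n^{\epsilon/2}$ with $\epsilon$ and $\eta$ fixed and $n$ large. The result is a partition of the edges with overlap at most $n^{\epsilon}$ in which every part has threshold rank $(\log n)^{O(\log(1/\eta)/\epsilon)}$.

\begin{theorem}[Optimality]\label{thm:lower}
There are absolute constants $c,\kappa_0>0$ such that the following hold for $n=2^D$ and $\kappa\ge\kappa_0$.
\begin{enumerate}
\item[(a)] If $0<s\le10^{-3}$ and $\kappa\le c\log n$, there is a weighted graph on $n$ vertices in which every soft partition of loss at most $s$ has a piece with $N_{s/\kappa}(\phi)\ge n^{c\log\kappa/\kappa}$.
\item[(b)] If $\eta\le1/4$ and $\Lambda=\eta^{-\kappa}\le n^{c}$, there is a $\Delta$-regular graph on $n$ vertices in which every subgraph $H$ without isolated vertices and with average degree at least $\Delta/\Lambda$ has $\rank_\eta(H)\ge n^{c\log\kappa/\kappa}$.
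\end{enumerate}
\end{theorem}

Part (a) applies in particular to ordinary partitions. In part (b), any family with overlap at most $\Lambda/2$ that covers half of the edges contains a subgraph of average degree at least $\Delta/\Lambda$. Thus Theorems~\ref{thm:soft} and~\ref{thm:overlap} both have the optimal exponent, including the factor $\log\kappa$. The extremal examples are walks on the hypercube.

\section{Application to Unique Games}

A unique game on $n$ variables with $q\ge2$ labels is a distribution of triples $(U,V,\sigma)$, where $\sigma$ is a permutation of $[q]$. We assume without loss of generality that $(V,U,\sigma^{-1})$ has the same distribution and that every variable occurs. A labeling $b$ satisfies a triple if $\sigma(b(U))=b(V)$, and its value is the probability of this event. For $y\in\R^q$, write $(\sigma y)_a=y_{\sigma(a)}$. A piece $\phi$ of the underlying graph defines the form
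\[
\widehat\En_\phi(y)=\frac{\E\big[\phi(U)\phi(V)\,|y(U)-\sigma y(V)|^2\big]}{2\|\phi\|^2}
\]
on $\R^q$-valued functions, where $|\cdot|$ is the Euclidean norm. Let $\widehat L_\phi$ be the corresponding operator.

The algorithm labels the variables in rounds. The game \emph{restricted} to a set $W$ is obtained by conditioning on $U\in W$ and replacing every triple with $V\notin W$ by $(U,U,\mathrm{id})$. A labeled set $(S,b)$ \emph{spoils} a triple if the triple has an endpoint in $S$, unless both endpoints are in $S$ and $b$ satisfies it. To select at most one label per variable, define $\Gamma:\R^q\to\R^q$ by
\[
\Gamma(y)_a=\min\Big\{1,\big(y_a-\max_{a'\ne a}y_{a'}\big)_+\Big\}.
\]

\begin{algo}[Peeling a unique game]\label{alg:ug}\leavevmode
\begin{enumerate}
\item \textbf{(Initialization)} Given $\epsilon$ and $\kappa$, set $W=\Vs$.
\item \textbf{(Termination)} If $\nu(W)<300\kappa\epsilon$, label $W$ arbitrarily and stop. Otherwise, restrict the game to $W$ and set $\tau=300\epsilon/\nu(W)$ and $s=\kappa\tau$.
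\item \textbf{(Enumeration)} Sample $\lceil6\log n\rceil$ pieces independently by Algorithm~\ref{alg:soft}. For each piece $\phi$, enumerate a $1/10$-net of the unit ball of the span of the eigenfunctions of $\widehat L_\phi$ with eigenvalues at most $\tau$.
\item \textbf{(Rounding)} For each net point $y$, put $\Psi(u)=\phi(u)\Gamma(y(u))$. Form the nonempty level sets $S$ of $|\Psi|$, labeling $u\in S$ by the nonzero coordinate of $\Psi(u)$.
\item \textbf{(Peeling)} Among all these labeled sets, choose one that minimizes the ratio of spoiled weight to measure in the restricted game. Fix its labels, remove it from $W$, and return to Step 2. If there is no such set, report failure.
\end{enumerate}
\end{algo}

\begin{theorem}[Unique Games via Algorithm~\ref{alg:ug}]\label{thm:ug}
Let $\epsilon\ge1/n$ and $\kappa\ge3$, and suppose that the game has a labeling of value at least $1-\epsilon$. With probability at least $1-1/n$, Algorithm~\ref{alg:ug} returns a labeling of value at least $1-600\sqrt{\kappa\epsilon}$. Its running time is $\exp\{O(q\,n^{132\log\kappa/\kappa})\}$ times a polynomial in the input size.
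\end{theorem}

For $0<\beta\le1/2$, taking $\kappa$ to be a large constant multiple of $\log(1/\beta)/\beta$ gives value $1-O(\sqrt{\epsilon\log(1/\beta)/\beta})$ in time $\exp(O(qn^\beta))$, up to the polynomial factor. For small $\epsilon$, taking $\kappa=1/(1200^2\epsilon)$ gives value $1/2$ in time
\[
\exp\big\{O\big(q\,n^{O(\epsilon\log(1/\epsilon))}\big)\big\}.
\]

\section{Discussion}

The article shows that a single exponent, $\log\kappa/\kappa$, describes the best threshold rank attainable by overlapping decompositions, both when little weight may be lost and when the overlap is large. The upper bounds charge each cut to the logarithm of the reduction in size that it achieves. Fractional splits keep these charges additive, which is the source of the improvement for Unique Games.

Two questions remain. First, Theorem~\ref{thm:lower} concerns decompositions and is not a complexity lower bound. It shows that a substantially smaller exponent in Theorem~\ref{thm:ug} cannot come from a better worst-case bound in Theorem~\ref{thm:soft}, but it does not exclude other algorithms. Second, Theorem~\ref{thm:soft} uses fractional pieces. Rounding a piece to a vertex set may increase its threshold rank, so the optimal trade-off for ordinary partitions with small loss is not determined here.

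\appendix

\section{Illustrative Example}\label{app:example}

Consider a cycle whose length is a multiple of an integer $w\ge2$ and is at least $3w$. Cutting it into arcs of $w$ vertices loses the fraction $1/w$ of the edges. Alternatively, take the windows
\[
\phi_j(u)=\cos\{\pi(u-jw)/(2w)\}\quad\text{for }|u-jw|\le w,
\]
extended by zero. Their squares sum to one, and the shares of every edge sum to $\cos\{\pi/(2w)\}$. The loss is therefore at most $\pi^2/(8w^2)$, with pieces of comparable size. This quadratic gap is the cost of Cheeger rounding. Algorithm~\ref{alg:soft} avoids paying it at each level of the recursion.

\section{Technical Proofs}

\subsection{Proof of Proposition~\ref{prop:decay}}

Fix $z$. Since $f_{t-1}=(I+L_\phi)f_t$, we have $a_{t-1}\ge a_t+2\En_\phi(f_t)$. If $a_t\ge16$ and $f_t$ is not slow, then
\[
a_{t-1}\ge a_t\Big(1+\frac{2\log a_t}{\ell}\Big).
\]
Moreover, $a_t\le a_0=1/\pi(z)\le n^4$, so $2\log a_t/\ell\le s/4\le1$. Using $\log(1+x)\ge x/2$ on $[0,1]$, we obtain
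\[
\log a_{t-1}\ge(1+1/\ell)\log a_t\ge e^{1/(2\ell)}\log a_t.
\]
Because $a_t$ is nonincreasing, it follows that $\log a_t\le\max\{\log16,\,4e^{-t/(2\ell)}\log n\}$ for all $t$. Finally, $P_\phi^{2t}(z,z)=\pi(z)a_t$ by reversibility. Summing over $z$ proves the claim. \qed

\subsection{Proof of Theorem~\ref{thm:soft}}

\textbf{Step 1: the cost of a split.} Let $\omega=(1-\theta^2,\,2\theta)/(1+\theta^2)$, a unit vector in $\R^2$. By the definition of $\En$,
\begin{equation}\label{eq:ims}
\En(\phi_0)+\En(\phi_1)-\En(\phi)=\tfrac12\E\big[\phi(U)\phi(V)\,|\omega(U)-\omega(V)|^2\big].
\end{equation}
For a light vertex $z$, the right side is at most
\[
2\,\E\big[\phi(U)1_z(U)\phi(V)\big]\le2\sqrt{\pi_\phi(z)}\,\|\phi\|^2\le2n^{-2}\|\phi\|^2.
\]
The squared norms at each depth of the tree sum to at most one. Hence all light splits together cost at most $2/n$.

Now consider a slow density $f$ with $a=\|f\|_\pi^2$ and $g=(f-a/4)_+$. Let $\mu$ be the $\pi$-measure of the support of $g$. Markov's inequality gives $\mu\le4/a\le a^{-1/2}$. The pointwise bound $g^2\ge f^2-af/2$ gives $\|g\|_\pi^2\ge a/2$. Thus $\theta$ is well defined and takes both values $0$ and $1$. Truncation does not increase energy, so \eqref{eq:slow} yields
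\[
\En_\phi(\theta)\le\frac4\ell\log(1/\mu)\,\|\theta\|_\pi^2.
\]
The vector $\omega$ has angle $2\arctan\theta$ and is therefore $2$-Lipschitz in $\theta$. Also, $\phi_1\ge\theta\phi$. The cost \eqref{eq:ims} is consequently at most
\begin{equation}\label{eq:cost}
4\|\phi\|^2\En_\phi(\theta)\le\frac{16}{\ell}\,\|\phi_1\|^2\log(1/\mu).
\end{equation}

\textbf{Step 2: the information budget.} Draw $U\sim\nu$, and then draw a leaf $Z$ with $\P(Z=\phi\mid U)=\phi(U)^2$. The path to $Z$ passes through a node $\phi$ with probability $\|\phi\|^2$, and conditionally on this event $U$ has distribution $\pi_\phi$. Writing $\mathrm{KL}$ for relative entropy, the chain rule gives
\[
\sum_{\phi\text{ internal}}\ \sum_{j=0}^1\|\phi_j\|^2\,\mathrm{KL}(\pi_{\phi_j}\,\|\,\pi_\phi)=I(Z;U)\le\log n.
\]
At a slow split, $\pi_{\phi_1}$ is supported on a set of $\pi_\phi$-measure $\mu$, so its relative entropy is at least $\log(1/\mu)$. All other terms are nonnegative. The root has $\En(1)=0$, and summing \eqref{eq:cost} over the tree gives
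\[
\loss(\Phi)\le\frac{16\log n}{\ell}+\frac2n\le s.
\]

\textbf{Step 3: counting eigenvalues.} Every leaf satisfies the hypotheses of Proposition~\ref{prop:decay}. Each eigenvalue of $L_\phi$ that is at most $\tau$ contributes at least $(1+\tau)^{-2t}$ to $\tr P_\phi^{2t}$, which proves the first inequality. Take $t=\lceil2\ell\log\kappa\rceil$. Since $\tau\ell=32\log n/\kappa$ and $\tau\le1/3$,
\[
(1+\tau)^{2t}\tr P_\phi^{2t}\le e^{2/3}\,n^{128\log\kappa/\kappa}\cdot16\,n^{4/\kappa}\le R(\kappa). \tag*{\qed}
\]

\subsection{Proof of Theorem~\ref{thm:overlap}}

We first record a local Cheeger inequality for walks that may be far from lazy.

\begin{lemma}\label{lem:cheeger}
Let $f$ be a probability density with respect to $\pi=\pi_H$. Put $a=\|f\|_\pi^2$, and suppose that $\|P_Hf\|_\pi^2\ge\rho a$ for some $\rho>0$. Then a nonempty level set $S$ of $f+P_Hf$ satisfies
\[
\pi(S)\le\frac{32}{\rho a},\qquad \vol(H[S])\ge\frac{\rho^2}{32}\sum_{v\in S}d_H(v).
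\]
\end{lemma}

\noindent\textbf{Proof of Lemma~\ref{lem:cheeger}.} Let $(U,V)$ be a uniform directed edge of $H$, and let $h=f+P_Hf$. Then $\E h(U)=2$ and $a\le\|h\|_\pi^2\le4a$. Nonnegativity gives
\[
\E\,h(U)h(V)\ge2\|P_Hf\|_\pi^2\ge\tfrac\rho2\|h\|_\pi^2.
\]
Put $\xi=\rho a/16$ and $g=(h-\xi)_+$. The support of $g$ has measure at most $2/\xi$. Since $h(u)h(v)\le g(u)g(v)+\xi h(u)+\xi h(v)$,
\[
\E\,g(U)g(V)\ge\tfrac\rho2\|h\|_\pi^2-4\xi\ge\tfrac\rho4\|h\|_\pi^2\ge\tfrac\rho4\|g\|_\pi^2,
\]
and in particular $g\ne0$. Write $g(U)g(V)$ as the product of the minimum and the maximum. The second moment of the maximum is at most $2\|g\|_\pi^2$, so the Cauchy--Schwarz inequality gives
\[
\E\min\{g(U),g(V)\}^2\ge\frac{\rho^2}{32}\|g\|_\pi^2.
\]
With $S_x=\{g^2>x\}$, this reads $\int_0^\infty\P(U,V\in S_x)\,dx\ge(\rho^2/32)\int_0^\infty\pi(S_x)\,dx$. Some nonempty $S_x$ therefore has the required properties. \qed

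\medskip
\textbf{Step 1: the degrees.} Suppose that a subgraph on a vertex set $S$ has positive volume at least $2r\,d_G(S)$. Pruning it at level $r$ leaves a nonempty graph, because deleting $v$ reduces the volume by less than $2r\,d_G(v)$. This applies in Step 2 of Algorithm~\ref{alg:overlap}.

In a shrinking step, $\rho\le1/64$ and $d_H\ge r\,d_G$ on $H$. Lemma~\ref{lem:cheeger} gives
\[
\vol(H[S])\ge\frac{\rho^2}{32}\,r\,d_G(S)\ge2\rho^3r\,d_G(S),
\]
so the pruned graph is again nonempty. Furthermore, $\pi_H(S)\le\rho^{-2}/a_t\le a_t^{-1/2}$ because $\ell\ge24$. Thus the step multiplies the volume by at most $a_t^{-1/2}$ and multiplies $r$ by $a_t^{-3/\ell}$. The volume stays between $2$ and $n^2$, so the values $a_t$ used to construct one output have product at most $n^4$. The final level is at least $\Lambda^{-1/2}n^{-12/\ell}\ge1/\Lambda$. The bounds on overlap and coverage follow from edge-disjointness and the termination rule.

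\textbf{Step 2: the rank.} When shrinking ends, $a_t\ge64^\ell$ implies $\log a_{t+1}\le(1-1/\ell)\log a_t$. As $a_0\le n^2$ and $a_t$ is nonincreasing,
\[
\log\tr P_H^{2t}\le\max\{\ell\log64,\ 2e^{-t/\ell}\log n\}.
\]
The same decay shows that only $O(\ell\log\log n)$ values of $t$ need to be tested, so the algorithm takes polynomial time.

Put $y=\log(1/\eta)\ge\log4$. Then $\ell\le25\log n/(\kappa y)$ and $y\le\log n/\kappa$. For $t=\lceil\ell\log\kappa\rceil$,
\[
\log\rank_\eta(H)\le2ty+\log\tr P_H^{2t}\le(50\log\kappa+2+75)\frac{\log n}{\kappa}\le\frac{128\log\kappa}{\kappa}\log n. \tag*{\qed}
\]

\subsection{Proof of Theorem~\ref{thm:lower}}

Both parts use the same test function. For integers $D\ge m\ge2^{96}$, let $w=\lfloor D/m\rfloor$, so that $wm\ge D/2$. Define the unit vectors
\[
x(u)=\bigotimes_{i=1}^{wm}\Big(\sqrt{1-1/m},\ u_i/\sqrt m\Big),\qquad u\in\{-1,1\}^D.
\]
If $u$ and $v$ differ in $k$ coordinates, then $\langle x(u),x(v)\rangle\ge(1-2/m)^k$. The next lemma shows that $x$ remains high-dimensional under any distribution of nearly full entropy.

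\begin{lemma}\label{lem:spread}
For every distribution $\pi$ on $\{-1,1\}^D$, there is a set $B$ of uniform measure at most $e^{-3D/64}$ with the following property. If $x^{\circ}$ is the coordinatewise orthogonal projection of $x$ onto an $M$-dimensional subspace of $L^2(\pi)$, then
\[
\|x^{\circ}\|_\pi\le\pi(B)^{1/2}+e^{-w/96}+M^{1/2}m^{-w/96}.
\]
\end{lemma}

\noindent\textbf{Proof of Lemma~\ref{lem:spread}.} The values of $x^{\circ}$ lie in a subspace of dimension at most $M$. Let $Q$ be the orthogonal projection onto it. Since $\|x^{\circ}\|_\pi^2=\langle Qx,x^{\circ}\rangle_\pi$, it suffices to bound $\|Qx\|_\pi$.

Let $U\sim\pi$, and divide its first $wm$ coordinates into blocks $U_1,\ldots,U_w$ of length $m$. The matrix $\E[U_jU_j^\top\mid U_{<j}]$ has trace $m$. Let $\Pi_j$ project onto its eigenvectors with eigenvalues above $\sqrt m$, and set $\Pi_j=0$ on prefixes of probability zero. Thus $\Pi_j$ depends only on the preceding blocks and has rank at most $\sqrt m$. Define
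\[
B=\Big\{u:\ \sum_{j=1}^w|\Pi_ju_j|^2\ge wm/2\Big\}.
\]
For a projection $\Pi$, a uniform sign vector $X$ and a standard Gaussian vector $\zeta$,
\[
\E\,e^{|\Pi X|^2/4}=\E\,e^{\langle\Pi\zeta,X\rangle/\sqrt2}\le\E\,e^{|\Pi\zeta|^2/4}=2^{\rank(\Pi)/2}.
\]
Applying this block by block shows that $B$ has uniform measure at most $e^{-wm/8}\,2^{w\sqrt m/2}\le e^{-3D/64}$.

Write $x=x_1\otimes\cdots\otimes x_w$ according to the blocks. Consider the $m$ coordinates of $x_j$ in which exactly one tensor factor contributes its second entry. They form the vector $\alpha U_j/\sqrt m$, where $\alpha^2=(1-1/m)^{m-1}\ge1/e$. Let $p_j=\alpha(I-\Pi_j)U_j/\sqrt m$, placed in these coordinates, and let $r_j=x_j-p_j$. Then $p_j\perp r_j$ and
\[
\E[p_jp_j^\top\mid U_{<j}]\preceq m^{-1/2}I,\qquad \E[r_jr_j^\top\mid U_{<j}]\preceq I.
\]
Expand $x=\sum_{J\subseteq[w]}x_J$, where $x_J$ has the factor $p_j$ for $j\in J$ and the factor $r_j$ otherwise. Integrating the blocks from last to first gives $\E[x_Jx_J^\top]\preceq m^{-|J|/2}I$. Hence
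\[
\sum_{|J|\ge w/12}\|Qx_J\|_\pi\le2^wM^{1/2}m^{-w/48}\le M^{1/2}m^{-w/96}.
\]

For fixed $u$, the vectors $x_J$ are orthogonal. Their squared norms are the probabilities of a random set $J$ that contains each $j$ independently with probability $|p_j|^2$. Outside $B$, its expected size is at least $\alpha^2w/2\ge w/6$. By Chernoff's inequality, the sets with $|J|<w/12$ then have total probability at most $e^{-w/48}$. The sum of the corresponding terms $x_J$ therefore has squared $L^2(\pi)$-norm at most $\pi(B)+e^{-w/48}$. The triangle inequality completes the proof. \qed

\medskip
\noindent\textbf{Proof of part (a).} Put $\lambda=1000s$. Let $U$ be uniform on the cube. Obtain $V$ by flipping one uniformly chosen coordinate with probability $\lambda$, and let $V=U$ otherwise. A soft partition of loss at most $s$ has a piece with $\En(\phi)\le s\|\phi\|^2$.

The logarithmic Sobolev inequality of \citet{gross} states that
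\[
\E\Big[\phi(U)^2\log\frac{\phi(U)^2}{\|\phi\|^2}\Big]\le\frac12\sum_{i=1}^D\E\{\phi(U)-\phi(U^{(i)})\}^2,
\]
where $U^{(i)}$ has its $i$th coordinate flipped. The right side equals $D\En(\phi)/\lambda$. Therefore $\pi=\pi_\phi$ satisfies $\mathrm{KL}(\pi\|\nu)\le D/1000$.

Take $m=\lceil4000\kappa\rceil$. For large $\kappa_0$ and small $c$, we have $m\ge2^{96}$ and $w\ge800$. Data processing gives $\pi(B)\log\{1/\nu(B)\}\le\mathrm{KL}(\pi\|\nu)+\log2$, and so $\pi(B)\le1/25$.

Summing the energies of the coordinates of $x$, we have
\[
\En_\phi(x)\le\frac2m\cdot\frac{\E[\phi(U)\phi(V)1\{U\ne V\}]}{\|\phi\|^2}\le\frac{2\lambda}{m}\le\frac{s}{2\kappa}.
\]
Let $x^{\circ}$ be the projection onto the $M=N_{s/\kappa}(\phi)$ eigenfunctions with eigenvalues at most $s/\kappa$. Then $\|x^{\circ}\|_\pi^2\ge1/2$. Lemma~\ref{lem:spread} gives $M^{1/2}m^{-w/96}\ge0.3$, and hence $M\ge m^{w/96}$, because $m^{w/96}\ge2^w$. Since $w\ge D/(2m)$ and $\kappa\le m\le4001\kappa$, the claim follows. \qed

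\medskip
\noindent\textbf{Proof of part (b).} Let $k=\lceil256\log\Lambda\rceil$, and join two points of the cube when they differ in exactly $k$ coordinates. For small $c$, we have $k\le D/10^4$. Let $H$ have average degree at least $\Delta/\Lambda$ and a vertex set $S$ of uniform measure $\mu$.

Let $X$ be uniform, and obtain $Y$ by flipping each coordinate independently with probability $\delta=k/D$. The hypercontractive inequality \citep{bonami,beckner} gives
\[
\P(X,Y\in S)\le\mu^{1/(1-\delta)}\le\mu^{1+\delta}.
\]
The number of flips has mode $k$ and variance at most $k$. By Chebyshev's inequality, it equals $k$ with probability at least $1/(7\sqrt k)$. Consequently, $\P(X,Y\in S)\ge\mu/(7\sqrt k\Lambda)$, and $1/\mu\le(7\sqrt k\Lambda)^{D/k}$. For large $\kappa_0$, the distribution $\pi=\pi_H$ therefore satisfies
\[
n\pi(u)\le\Lambda/\mu\le(7\sqrt k\Lambda)^{2D/k}\le e^{D/64}.
\]

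Put $y=\log(1/\eta)$ and $m=\lceil8k/y\rceil$. Then $2048\kappa\le m\le2313\kappa$ and $m\le D$, while $w\ge Dy/(18k)\ge500y$. Also, $\pi(B)\le e^{-D/32}\le e^{-w}$.

On every edge, $\langle x(u),x(v)\rangle\ge e^{-4k/m}\ge\sqrt\eta$. Let $x^{\circ}$ be the projection onto the $M\le\rank_\eta(H)$ eigenfunctions of $P_H$ with eigenvalues at least $\eta$. Then
\[
\sqrt\eta\le\langle x,P_Hx\rangle_\pi\le\|x^{\circ}\|_\pi^2+\eta,
\]
so $\|x^{\circ}\|_\pi^2\ge\eta$. Since $2e^{-w/96}\le\sqrt\eta/2$, Lemma~\ref{lem:spread} gives $M\ge(\eta/4)m^{w/48}\ge m^{w/96}$. The conclusion follows as in part (a). \qed

\subsection{Proof of Theorem~\ref{thm:ug}}

Consider one round. In Steps 1--4 below, all probabilities and norms refer to the restricted game. Its parameter $s$ lies in $[4/n,1]$. Let $b^*$ be a labeling of value at least $1-\epsilon$ in the original game. It violates at most a fraction $\epsilon'=\epsilon/\nu(W)$ of the restricted game, and $\tau=300\epsilon'$.

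\textbf{Step 1: the size of the net.} The operator $-\widehat L_\phi$ generates a reversible chain on pairs $(u,a)$. On functions of $u$ alone, $\widehat L_\phi$ agrees with $L_\phi$. Hence the Markov kernel $\widehat P=(I+\widehat L_\phi)^{-1}$ satisfies
\[
\sum_{a'}\widehat P^{2t}\big((z,a),(z,a')\big)=P_\phi^{2t}(z,z).
\]
It follows that $\tr\widehat P^{2t}\le q\tr P_\phi^{2t}$. By Theorem~\ref{thm:soft}, $\widehat L_\phi$ has at most $qR(\kappa)$ eigenvalues that are at most $\tau$. A grid gives the required net in time $\exp\{O(qR(\kappa))\}$. There are at most $n$ rounds, which proves the time bound.

\textbf{Step 2: a good piece.} Let $x(u)\in\R^q$ be the indicator vector of $b^*(u)$. The shares of each edge sum to at most one, so
\[
\sum_{\phi\in\Phi}\|\phi\|^2\,\widehat\En_\phi(x)=\E\Big[1\{b^*\text{ violates }(U,V,\sigma)\}\sum_{\phi\in\Phi}\phi(U)\phi(V)\Big]\le\epsilon'.
\]
Also, $\sum_\phi\En(\phi)\le s$. By Markov's inequality, a sampled piece satisfies
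\[
\widehat\En_\phi(x)\le3\epsilon'\qquad\text{and}\qquad\En(\phi)\le3s\|\phi\|^2
\]
with probability at least $1/3$. With probability at least $1-n^{-2}$, one of the samples in the round does so. Fix such a piece and write $\pi=\pi_\phi$.

\textbf{Step 3: a function of small energy.} The component of $x$ on eigenvalues above $\tau$ has squared norm at most $3\epsilon'/\tau=1/100$. Some net point $y$ therefore satisfies $\|y-x\|_\pi\le1/5$ and $\widehat\En_\phi(y)\le\tau$.

The map $\Gamma$ commutes with permutations and fixes indicator vectors. Each of its values has norm at most one and at most one nonzero coordinate. Each coordinate of $\Gamma$ is $\sqrt2$-Lipschitz, so $\Gamma$ is $2$-Lipschitz. Consequently,
\[
\|\Gamma(y)\|_\pi\ge3/5,\qquad\widehat\En_\phi(\Gamma(y))\le4\tau.
\]
For vectors $p,p'$ of norm at most one and numbers $\alpha,\alpha'\ge0$,
\[
|\alpha p-\alpha'p'|^2\le2\alpha\alpha'|p-p'|^2+2(\alpha-\alpha')^2.
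\]
Apply this to $\Psi=\phi\,\Gamma(y)$, extended by zero outside the support of $\phi$. Since $\tau\le s/3$,
\begin{equation}\label{eq:energy}
\E|\Psi(U)-\sigma\Psi(V)|^2\le(16\tau+12s)\|\phi\|^2\le18s\|\phi\|^2\le50s\,\E|\Psi(U)|^2.
\end{equation}

\textbf{Step 4: rounding.} For $\xi>0$, let $S_\xi=\{u:|\Psi(u)|^2>\xi\}$, labeled as in the algorithm. If $S_\xi$ spoils $(U,V,\sigma)$, then for some label $a$ exactly one of $\Psi(U)_a^2$ and $\Psi(V)_{\sigma(a)}^2$ exceeds $\xi$. By the Cauchy--Schwarz inequality and \eqref{eq:energy},
\begin{align*}
\int_0^\infty\P\{S_\xi\text{ spoils }(U,V,\sigma)\}\,d\xi
&\le\E\sum_a\big|\Psi(U)_a^2-\Psi(V)_{\sigma(a)}^2\big|\\
&\le2\sqrt{50s}\;\E|\Psi(U)|^2\le15\sqrt s\int_0^\infty\P(U\in S_\xi)\,d\xi.
\end{align*}
The set chosen in the round therefore has ratio at most $15\sqrt s$.

\textbf{Step 5: the total loss.} With probability at least $1-1/n$, every round finds a good piece. Let $v_j=\nu(W)$ at the start of round $j$. In the original game, the triples inside $W$ that are spoiled in this round have weight at most
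\[
15\sqrt{300\kappa\epsilon/v_j}\,(v_j-v_{j+1}).
\]
Any triple violated by the final labeling is either spoiled in the first round that labels one of its endpoints, or has both endpoints in the last set $W$. Since
\[
\sum_j\frac{v_j-v_{j+1}}{\sqrt{v_j}}\le\int_0^1v^{-1/2}\,dv=2,
\]
the violated weight is at most $520\sqrt{\kappa\epsilon}+300\kappa\epsilon$. This is at most $600\sqrt{\kappa\epsilon}$ whenever $600\sqrt{\kappa\epsilon}<1$, and otherwise the bound on the value is trivial. \qed

\end{document}
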